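\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.2cm]{geometry}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\ot}{\otimes}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cK}{\mathcal K}
\newcommand{\sC}{\mathsf C}
\newcommand{\sW}{\mathsf W}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dep}{dep}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\Hom}{Hom}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}

\title{Classification of Drinfeld twists of the standard Hopf algebra structure on a quantum affine algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
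We classify the regular Drinfeld twists of a quantum affine algebra of any untwisted or twisted type, for a transcendental parameter $q\in\CC$. Regular twists are the quantum counterpart of classical twists given by finite tensors. Up to regular gauge equivalence they are in bijection with multiplicative Belavin--Drinfeld quadruples on the affine Dynkin diagram. A twist is not assumed to have a classical limit or to respect any grading. The main step shows that the element implementing the square of the twisted antipode acts locally finitely. Its eigenvalues then produce the principal grading and a triangular form of the twist. We also obtain the classification for parabolic subalgebras.
\end{abstract}

\section{Introduction}

A Drinfeld twist of a Hopf algebra $H$ is an invertible element $J$ of $H\ot H$, or of a completion of it, such that
\begin{equation}\label{eq:twist}
J_{12,3}J_{12}=J_{1,23}J_{23},\qquad (\varepsilon\ot1)J=(1\ot\varepsilon)J=1,
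\end{equation}
where $J_{12,3}=(\Delta\ot1)J$ and $J_{1,23}=(1\ot\Delta)J$; see \cite{Dr}. A twist gives a new coproduct $J^{-1}\Delta J$ and turns an $R$-matrix $R$ into the $R$-matrix $J_{21}^{-1}RJ$. Two twists $J,J'$ are gauge equivalent if
\begin{equation}\label{eq:gauge}
\Delta(x)J'=J(x\ot x)
\end{equation}
for some invertible $x$. The infinitesimal version of a Drinfeld twist is a classical twist of a Lie bialgebra.

For standard Lie bialgebras the classical twists are known. Belavin and Drinfeld \cite{BD} treated simple Lie algebras and trigonometric $r$-matrices depending on one parameter. Abedin and Maximov \cite{AM} treated arbitrary finite tensors on a loop algebra: up to a regular equivalence, each classical twist comes from a Belavin--Drinfeld (BD) quadruple. It is also known how to pass from classical twists to quantum ones. Etingof, Schedler and Schiffmann \cite{ESS}, building on \cite{JKOS}, gave a product formula in finite type and pointed out that it extends to Kac--Moody algebras. Halbout \cite{Ha} quantized all classical twists over formal power series; see \cite{KPSST} for polynomial Lie algebras.

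This paper answers the converse question for a numerical value of $q$: does a quantum affine algebra have any other twists? Deformation theory does not decide this, since a twist need not have a classical limit. The classifications that we know from the literature concern finite type. They cover $SL(3)$ \cite{EO,Ohn} and the unitary twists of compact quantum groups \cite{NY}. We know of none for a quantum affine algebra, even of type $A_1^{(1)}$.

Let $U$ be the quantized enveloping algebra of an affine Kac--Moody algebra, with $q\in\CC$ transcendental. Let $U_0,\dots,U_l$ be its subalgebras of semisimple rank one, each containing the Cartan torus, and put $U^{[r]}=(U_0U_1\cdots U_l)^r$. We call a twist $J$ \emph{regular} if it acts naturally on tensor products of integrable modules and, for some $r$,
\[
J^{\pm1}(v\ot v')\in U^{[r]}v\ot U^{[r]}v'\qquad\text{for all }v,v'.
\]
Regular gauge transformations are defined in the same way. For $q=1$, a bound of this kind holds for every finite tensor over the Kac--Moody algebra and for every element of the minimal Kac--Moody group. The definition allows infinite sums and puts no restriction on their coefficients. For instance, Lusztig's braid operators are regular.

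Integrable modules are infinite-dimensional, so at first there are no eigenvectors or traces to work with. The following result supplies them.

\begin{maintheorem}\label{thm:A}
The regular gauge transformations from a regular twist to itself form a group which acts locally finitely on every integrable module.
\end{maintheorem}

A \emph{multiplicative BD quadruple} $Q=(\Gamma_1,\Gamma_2,\gamma,\omega)$ consists of a bijection $\gamma\colon\Gamma_1\to\Gamma_2$ between sets of vertices of the affine Dynkin diagram and an alternating bicharacter $\omega$ of the weight lattice $P$ such that
\begin{equation}\label{eq:BD}
\omega(\alpha_i-\alpha_{\gamma(i)},\mu)=q^{(\alpha_i+\alpha_{\gamma(i)},\,\mu)}\qquad\text{for all } i\in\Gamma_1,\ \mu\in P.
\end{equation}
This forces $\gamma$ to be a nilpotent isometry. The product formula of \cite{ESS} attaches to $Q$ a regular twist $J_Q$. Our main result says that there are no others.

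\begin{maintheorem}\label{thm:B}
Every regular twist of $U$ is regularly gauge equivalent to $J_Q$ for exactly one multiplicative BD quadruple $Q$.
\end{maintheorem}

For a proper set $\Sigma$ of vertices let $\mathcal P_\Sigma\subset U$ be the standard parabolic subalgebra.

\begin{maintheorem}\label{thm:C}
Every regular twist of $\mathcal P_\Sigma$ is equivalent, by a regular gauge transformation of $\mathcal P_\Sigma$, to $J_Q$ for exactly one $Q$ with $\Gamma_1\subseteq\Sigma$.
\end{maintheorem}

These are quantum versions of the two classification theorems of \cite{AM}. We note some consequences.
\begin{itemize}
\item After a regular gauge transformation, every regular twist is homogeneous for the principal grading, and each of its two legs lies in a Levi subalgebra of finite type.
\item The discrete invariant of a quantum twist is the same triple $(\Gamma_1,\Gamma_2,\gamma)$ as in the classical theory. The set of continuous parameters can be disconnected, so not every twist is obtained by exponentiating classical data (Section \ref{sec:trig}).
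\item The automorphisms of $J_Q$ are the elements $s$ of the Cartan torus with $s(\alpha_i)=s(\alpha_{\gamma(i)})$ for $i\in\Gamma_1$.
\end{itemize}

The proof does not use the classical classification. Its basic invariant is the square of the twisted antipode, which is also the starting point of \cite{Ohn}. We adapt three further known ideas: expectation values of intertwiners \cite{EV}, the recovery of the dominance order from tensor products \cite{KLV}, and reflections of coideal subalgebras \cite{HK}. Throughout, $U$ contains the central element and the derivation. Twists defined only at level zero, and algebraic values of $q$, are not treated.

\section{Preliminaries}

\subsection{Quantum affine algebras}

Fix an affine Cartan matrix with index set $I=\{0,\dots,l\}$, simple roots $\alpha_i$, Weyl group $\sW$ and weight lattice $P=\bigoplus\ZZ\Lambda_i\oplus\ZZ\delta$. For $\mu=\sum\mu_i\Lambda_i+m\delta$ put $|\mu|=\sum|\mu_i|$. Let $P^+$ be the set of dominant weights and $\rho=\sum\Lambda_i$. We fix a non-degenerate invariant rational form with $(\alpha_i,\mu)=d_i\mu_i$, $d_i\in\ZZ_{>0}$, and write
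\[
h(\mu)=(2\rho,\mu).
\]
For $\Sigma\subseteq I$, $\ZZ\Sigma$ is the span of the $\alpha_i$ with $i\in\Sigma$, and $\mu\perp\Sigma$ means that $\mu_i=0$ for $i\in\Sigma$. Every proper subset of $I$ is of finite type.

\begin{lemma}\label{lem:rho}
Let $\Sigma\subsetneq I$. Let $\xi$ be a real linear form on $P$ which vanishes on $\ZZ\Sigma$ and agrees with $h$ on all dominant $\lambda\perp\Sigma$. Then $\xi(\lambda)<h(\lambda)$ for every other dominant $\lambda$.
\end{lemma}

\begin{proof}
The form $h-\xi$ is the pairing with a vector of $\mathbb R\Sigma$, and it agrees with $h$ on $\ZZ\Sigma$. So this vector is the sum of the positive roots of $\Sigma$.
\end{proof}

Fix a transcendental $q\in\CC$ together with a logarithm, and put $q_i=q^{d_i}$. Let $T=\Hom(P,\CC^*)$, let $q^\mu\in T$ be the character $q^{(\mu,\cdot)}$, and put $K_i=q^{\alpha_i}$. The algebra $U$ is generated by $E_i,F_i$ and the group $T$, with the usual relations \cite{Lu} and
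\[
\Delta E_i=E_i\ot1+K_i\ot E_i,\qquad \Delta F_i=F_i\ot K_i^{-1}+1\ot F_i,\qquad \Delta t=t\ot t .
\]
The antipode satisfies $S^2=\operatorname{Ad}q^{-2\rho}$. The notation $U^\pm$, $U^{\ge0}$ has its usual meaning. We write $U_\Sigma$ for the subalgebra generated by $T$ and $E_i,F_i$ with $i\in\Sigma$, and put $U_i=U_{\{i\}}$ and $\mathcal P_\Sigma=U_\Sigma U^+$.

A module is \emph{integrable} if it is $P$-graded and the $E_i,F_i$ act locally nilpotently. For $\lambda\in P^+$, let $V_\lambda$ and $V_{-\lambda}$ be the simple modules with highest vector $v_\lambda$ and lowest vector $v_{-\lambda}$. Let $v_\lambda^*$ be the coordinate of $v_\lambda$ in the weight decomposition, and let $\iota\colon V_{\pm(\lambda+\mu)}\to V_{\pm\lambda}\ot V_{\pm\mu}$ be the canonical embeddings. We write $\cO$ for the class of finite tensor products of modules $V_\lambda$. The \emph{depth} $\dep v$ of a vector $v\in V_{\lambda^1}\ot\dots\ot V_{\lambda^n}$ is the largest height of $\lambda-\mu$, where $\lambda=\sum\lambda^k$ and $\mu$ is a weight occurring in $v$.

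We use the following standard facts; see \cite{Lu,Jo,Kac}. The letter $C$ denotes constants which may change from line to line.

\begin{itemize}
\item[(F1)] Modules in $\cO$ are direct sums of modules $V_\lambda$, and these have the classical characters. The algebra $U$ acts faithfully on $\bigoplus V_\lambda$. For fixed $\eta$ and large $\lambda_i$, the map $U^-_{-\eta}\to V_\lambda[\lambda-\eta]$ is bijective.

\item[(F2)] The vector $v_{-\lambda}\ot v_\nu$ generates $V_{-\lambda}\ot V_\nu$. A vector $v$ of weight $\nu-\lambda$ in an integrable module is its image under a morphism if and only if $E_i^{\lambda_i+1}v=F_i^{\nu_i+1}v=0$ for all $i$ \cite[23.3]{Lu}. The same holds with the two factors exchanged. The multiplicity of $V_{\nu+\mu}$ in $V_\nu\ot V_\lambda$ is $\dim\{v\in V_\lambda[\mu]\mid E_i^{\nu_i+1}v=0\ \forall i\}$.

\item[(F3)] With $\lambda$ as in the definition of depth, all weights satisfy $(\mu,\mu)\le(\lambda,\lambda)$. In $V_\lambda$ equality holds only on $\sW\lambda$ \cite[11.4]{Kac}. Since the form is positive definite on $\ZZ I/\ZZ\delta$, a vector of depth at most $m$ is therefore killed by all $E_i^N,F_i^N$ with $N\ge C(1+|\lambda|+\sqrt{|\lambda|m})$. The vectors of depth at most $m$ in $V_\lambda$ form a space of dimension at most $e^{C\sqrt m}$.

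\item[(F4)] For $w\in\sW$, the dimension of the Demazure module $U^+V_{n\rho}[nw\rho]$ grows like $n^{\ell(w)}$. Indeed, it has the classical character \cite{Kas}, and the Schubert variety has dimension $\ell(w)$ \cite{Ku}.

\item[(F5)] The class $\cO$ has the braiding $c=\Xi_0\,q^{-(\cdot,\cdot)}\tau$. Here $\tau$ is the flip and $\Xi_0=1-\sum(q_i-q_i^{-1})F_i\ot E_i+\cdots$ is the quasi-$R$-matrix, whose components in $U^-_{-\eta}\ot U^+_\eta$ are non-degenerate tensors. On a summand $V_\pi\subset V_\nu\ot V_\nu$ the operator $c^2$ is the scalar $q^{2(\nu,\nu+2\rho)-(\pi,\pi+2\rho)}$.
\end{itemize}

\begin{lemma}\label{lem:Ur}
The spaces $U^{[r]}=(U_0\cdots U_l)^r$, $r\ge1$, have the following properties.
\begin{enumerate}
\item $U^{[r]}$ is a subcoalgebra, $U^{\ge0}U^{[r]}=U^{[r]}U^{\ge0}$, and $\dim U^{[r]}v<\infty$ in every integrable module. For $\Sigma\ne I$ we have $U_\Sigma\subset U^{[r]}$ for some $r$.
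\item For $v\in V_\lambda$, the vectors of $U^{[r]}v$ have depth at most $C_r(1+|\lambda|+\dep v)$.
\item Put $D^s_n=U^{[s]}v_{n\rho}$. There is a number $d_*$, independent of $r$ and $s$, such that $\dim U^{[r]}v=O(n^{rd_*})$ uniformly for $v\in D^s_n$.
\item $U^{[r]}v_{-\lambda}\ot U^{[r]}v_\nu\subseteq U^{[2r]}(v_{-\lambda}\ot v_\nu)$, and $V_{-\lambda}\ot U_\Sigma v_\nu=\mathcal P_\Sigma(v_{-\lambda}\ot v_\nu)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $U^{\ge0}U_i=U_iU^{\ge0}=\CC[F_i]U^{\ge0}$. In finite type, $U^\pm_\Sigma$ is spanned by the monomials along a reduced word of the longest element. This gives 1, and 2 follows from (F3). For $v\in D_n^s$, the space $U_iv$ is spanned by vectors $F_i^aE_i^bv'$, where $a,b=O(n)$ and $v'$ is one of the $O(n^{|I|})$ weight components of $v$. Iterating gives 3.

For 4, the space $D=U^{[r]}v_\nu$ is $U^{\ge0}$-invariant and is spanned by monomials in the $F_i$, lying in $U^{[r]}$, applied to $v_\nu$. As $F_i(v_{-\lambda}\ot v)=v_{-\lambda}\ot F_iv$, we get $v_{-\lambda}\ot D\subseteq U^{[r]}(v_{-\lambda}\ot v_\nu)$. Now use repeatedly that $\CC[E_i](A\ot D)=\CC[E_i]A\ot D$ for $T$-invariant $A$. The second formula is proved in the same way.
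\end{proof}

\subsection{Regular elements and twists}\label{sec:regular}

A natural endomorphism $x$ of the tensor product of $k$ integrable modules is \emph{$r$-bounded} if
\[
x(v_1\ot\dots\ot v_k)\in U^{[r]}v_1\ot\dots\ot U^{[r]}v_k\qquad\text{for all }v_1,\dots,v_k.
\]
It is \emph{regular} if it is $r$-bounded for some $r$. A twist or gauge transformation is called regular if both it and its inverse are. It \emph{belongs to $\mathcal P_\Sigma$} if the same inclusions also hold with $\mathcal P_\Sigma$ in place of $U^{[r]}$.

Passing to direct sums shows that an $r$-bounded element agrees with an element of $(U^{[r]})^{\ot k}$ on any finite set of vectors. On the spaces $(U^{[r]})^{\ot k}$, the product, coproduct and antipode are continuous for pointwise convergence. For the first two this follows from Lemma \ref{lem:Ur}.1. For the antipode use (F2) and the fact that $V_{-\lambda}\ot V_\nu$ has a non-degenerate invariant pairing with an integrable module. Hence these operations, and all Hopf algebra identities between them, extend to regular elements.

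Let $J$ be a regular twist, with $J^{\pm1}$ both $r$-bounded. Let $J_n$ be its $n$-fold iterate, so that $J_2=J$ and $J_3=J_{12,3}J_{12}$. By \eqref{eq:twist} it can be computed from any bracketing.

\begin{lemma}\label{lem:Jn}
The elements $J_n^{\pm1}$ are $2r$-bounded for all $n$.
\end{lemma}

\begin{proof}
Fix a position $k$. Group the factors into those before $k$, the $k$-th one, and those after $k$. Then $J_n=J_3\,(J_{k-1}\ot1\ot J_{n-k})$. So $J_n^{\pm1}(v_1\ot\dots\ot v_n)$ has its $k$-th leg in $U^{[2r]}v_k$. This holds for each $k$, and we intersect these conditions.
\end{proof}

The element $u_J=m(S\ot1)J$, where $m$ is the product, has inverse $m(1\ot S)J^{-1}$. Put
\[
\kappa=\kappa_J=q^{2\rho}S(u_J)^{-1}u_J .
\]
The standard formula for $\Delta(u_J^{-1}S(u_J))$, see \cite[Section 2]{AEGN}, says that
\begin{equation}\label{eq:kappa}
\Delta(\kappa)J=J(\kappa\ot\kappa).
\end{equation}
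On the one-dimensional module $V_{m\delta}$ the element $\kappa$ acts by $q^{h(m\delta)}$, because a normalized $2$-cocycle on $\ZZ$ takes the same value on $(m,-m)$ and $(-m,m)$. If regular elements $J,J',x$ satisfy \eqref{eq:gauge}, with $x$ an invertible operator, then
\begin{equation}\label{eq:ugauge}
u_{J'}=S(x)u_Jx,\qquad \kappa_{J'}=x^{-1}\kappa_Jx .
\end{equation}

Finally, let $\varsigma$ be the Chevalley involution $E_i\leftrightarrow F_i$, $t\mapsto t^{-1}$. It exchanges $V_\lambda$ and $V_{-\lambda}$. We call the regular twist $(\varsigma\ot\varsigma)J_{21}$ the \emph{mirror} of $J$.

\section{Twists of the standard structure}

\subsection{Cartan twists}

A bicharacter $\beta\colon P\times P\to\CC^*$ acts diagonally on weight spaces and is a regular twist. Put $\omega(\mu,\nu)=\beta(\mu,\nu)/\beta(\nu,\mu)$. Every alternating bicharacter $\omega$ arises in this way, and it determines $\beta$ up to a coboundary. We fix one $\beta$ for each $\omega$. Define
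\begin{gather*}
a_\mu=q^{\mu}\,\omega(\mu,\cdot)\in T,\qquad b_\mu=q^{-\mu}\,\omega(\mu,\cdot)\in T,\qquad a_i=a_{\alpha_i},\qquad b_i=b_{\alpha_i},\\
e_i=E_i\,\beta(\alpha_i,\cdot),\qquad f_i=(q_i-q_i^{-1})\beta(\alpha_i,\alpha_i)\,F_i\,\beta(\cdot,\alpha_i)^{-1}.
\end{gather*}
For $\Delta_\beta=\beta^{-1}\Delta\beta$ a direct computation gives
\begin{equation}\label{eq:multi}
\Delta_\beta e_i=e_i\ot1+a_i\ot e_i,\qquad \Delta_\beta f_i=f_i\ot b_i+1\ot f_i,\qquad [e_i,f_j]=\delta_{ij}(a_i-b_i).
\end{equation}
Let $N^+$ and $N^-$ be generated by the $e_i$ and by the $f_i$. Their components $N^\pm_\eta$ of weight $\pm\eta$ differ from those of $U^\pm$ by a factor in $T$. An element $\beta\Theta$ is a twist exactly when $\Theta$ is a twist for $\Delta_\beta$. Whenever $\beta$ is split off in this way, subscripts such as $12,3$ refer to $\Delta_\beta$.

The braiding becomes $\beta^{-1}c\beta=\Xi\,\Pi\,\tau$. Here $\Xi=\beta^{-1}\Xi_0\beta=1-\sum f_i\ot e_i+\cdots$, and $\Pi$ acts on vectors of weights $(\nu,\mu)$ by $a_\nu(\mu)^{-1}=b_\mu(\nu)$. Write $\cR=\Xi^{-1}=\sum\cR_\eta$ with $\cR_\eta\in N^-_\eta\ot N^+_\eta$. Put $\cR^a=\sum(\cR_\eta)_{13}(a_\eta)_2$ and $\cR^b=\sum(\cR_\eta)_{13}(b_\eta)_2$. The hexagon identities and the braid relation read
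\begin{equation}\label{eq:hex}
\cR_{12,3}=\cR^b\cR_{23},\qquad \cR_{1,23}=\cR^a\cR_{12},\qquad \cR_{12}\cR^b\cR_{23}=\cR_{23}\cR^a\cR_{12}.
\end{equation}

\subsection{Belavin--Drinfeld twists}\label{sec:BDtwists}

Condition \eqref{eq:BD} says that $b_i=a_{\gamma(i)}$.

\begin{lemma}\label{lem:res}
For fixed $\omega$, the $a_i$ are pairwise distinct and so are the $b_i$. The partial bijection $\gamma$ of $I$ defined by $b_i=a_{\gamma(i)}$ has no cycles. It preserves the numbers $a_i(\alpha_j)$, and hence the numbers $(\alpha_i,\alpha_j)$.
\end{lemma}

\begin{proof}
We have $a_\eta(\eta)=b_\eta(\eta)^{-1}=q^{(\eta,\eta)}$, which differs from $1$ for $\eta=\alpha_i-\alpha_j\ne0$. The sum $\eta$ of the simple roots in a cycle would satisfy $a_\eta=b_\eta$, that is $q^{2\eta}=1$, which is impossible. Finally,
\[
a_{\gamma(i)}(\alpha_{\gamma(j)})=b_i(\alpha_{\gamma(j)})=a_{\gamma(j)}(\alpha_i)^{-1}=b_j(\alpha_i)^{-1}=a_i(\alpha_j),
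\]
and $a_i(\alpha_j)a_j(\alpha_i)=q^{2(\alpha_i,\alpha_j)}$.
\end{proof}

In particular the domain and the range of $\gamma$ are of finite type. Also, there is a linear form $\zeta$ on $P$ with $\zeta(\alpha_{\gamma(i)})=\zeta(\alpha_i)+1$.

Call a matrix $\sC=(\sC_{ij})_{i,j\in I}$ \emph{admissible} if $\sC_{ij}=0$ unless $b_i=a_j$. The relations of $N^\pm$ and the coefficients of $\cR_\eta$, written in the generators, depend only on the numbers $a_i(\alpha_j)$. By Lemma \ref{lem:res}, the rules $\gamma_+e_i=\sum_j\sC_{ij}e_j$ and $\gamma_-f_j=\sum_i\sC_{ij}f_i$ therefore define endomorphisms of $N^\pm$, and $(1\ot\gamma_+)\cR=(\gamma_-\ot1)\cR$. Put
\[
X_k=(1\ot\gamma_+^k)\cR,\qquad \Theta_\sC=X_1X_2X_3\cdots .
\]
The product is finite. It is the product of \cite{ESS} in the present normalization. In each of its terms the two legs have the same height, and
\begin{equation}\label{eq:lin}
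\Theta_\sC=1+\sum_{i,j}\big(\sC(1-\sC)^{-1}\big)_{ij}f_i\ot e_j+\text{terms of greater height}.
\end{equation}

\begin{proposition}
For every admissible $\sC$, the element $\beta\Theta_\sC$ is a regular twist.
\end{proposition}

\begin{proof}
Regularity follows from Lemma \ref{lem:Ur}.1. Put $Y_{m,n}=(\gamma_-^m\ot1\ot\gamma_+^n)\cR^b$, $A_m=(X_m)_{12}$ and $B_n=(X_n)_{23}$. Since $a_{\gamma\eta}=b_\eta$, we have $(\gamma_-^m\ot1\ot\gamma_+^n)\cR^a=Y_{m-1,n+1}$ for $m\ge1$. So \eqref{eq:hex} gives, for $m,n\ge1$,
\[
(X_n)_{12,3}=Y_{0,n}B_n,\qquad (X_m)_{1,23}=Y_{m-1,1}A_m,\qquad A_mY_{m,n}B_n=B_nY_{m-1,n+1}A_m .
\]
Let $G_m=Y_{m,1}B_1Y_{m,2}B_2\cdots$. Moving $A_m$ to the left with the third relation gives $G_{m-1}A_m=Y_{m-1,1}A_mG_m$. Hence
\[
G_0A_1A_2\cdots=(Y_{0,1}A_1)(Y_{1,1}A_2)\cdots B_1B_2\cdots,
\]
which is \eqref{eq:twist} for $\Theta_\sC$.
\end{proof}

\subsection{Stable subspaces}

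For a twist $J$ put $c^J=J^{-1}cJ$. A subspace $W$ of $V\in\cO$ is \emph{stable} if
\[
c^J(W\ot V')\subseteq V'\ot W\qquad\text{for all }V'\in\cO .
\]
By one hexagon identity, the operators $(\varphi\ot1)c^J(\,\cdot\ot v')$ span a unital algebra $\mathcal A_J$, whose submodules are the stable subspaces. By the other one, $J(W\ot W')$ is stable if $W$ and $W'$ are. Gauge transformations carry stable subspaces to stable subspaces.

\begin{lemma}\label{lem:stable}
Let $J^{\pm1}$ be $r$-bounded and $V\in\cO$.
\begin{enumerate}
\item $\mathcal A_Jv\subseteq U^{[2r]}U^{\ge0}v$ for $v\in V$. In particular this space is finite-dimensional.
\item If $W$ is stable, then $U^{\ge0}W\subseteq U^{[2r]}W$.
\item For $v\in V_\nu$ and any basis $(z_k)$ of $V_\nu$,
\begin{equation}\label{eq:ptr}
\sum_k(1\ot z_k^*\kappa^{-1})\,c^J(v\ot z_k)=q^{-(\nu,\nu)-h(\nu)}v .
\end{equation}
The sum is finite by 1.
\end{enumerate}
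\end{lemma}

\begin{proof}
Part 1 follows from (F5) and Lemma \ref{lem:Ur}.1.

For 2, apply the map $x\ot y\ot z\mapsto x\ot yS(z)$ to $J_{1,23}=J_{12,3}J_{12}J_{23}^{-1}$. With $J=\sum J^{(1)}\ot J^{(2)}$ we get
\[
1=\sum\Delta(J^{(1)})\,J\,\big(1\ot u_J^{-1}S(J^{(2)})\big).
\]
So $W\ot V'\subseteq\Delta(U^{[r]})J(W\ot V')$. Therefore
\[
c(W\ot V')\subseteq\Delta(U^{[r]})J(V'\ot W)\subseteq V'\ot U^{[2r]}W .
\]
Apply this to $W\ot v_\lambda$ with large $\lambda_i$, and use (F1), (F5) and the $T$-invariance of $U^{[2r]}W$.

For 3, let $x\ot y\ot z$ act on $\phi\in\Hom_\CC(V_\nu,V_\nu\ot V_\nu)$ by $(x\ot y)\phi S(z)$. This action extends to regular elements. It preserves the space of those $\phi$ whose image lies in $V_\nu\ot A$ for some finite-dimensional $A$. On that space put $p(\phi)=\sum_k(1\ot z_k^*q^{-2\rho})\phi(z_k)$. Let $\phi_v(z)=v\ot z$. Then
\[
p\big((x\ot\Delta y)\phi\big)=\varepsilon(y)\,xp(\phi),\qquad (x\ot\Delta y)\phi_v=\varepsilon(y)\,\phi_{xv}.
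\]
By \eqref{eq:twist} we have $J_{23}c^J_{12}J_{23}^{-1}=J_{1,23}^{-1}c_{12}J_{1,23}$, and so $p(J_{23}c^J_{12}J_{23}^{-1}\phi_v)=p(c\,\phi_v)$. Since $\kappa^{-1}=u_J^{-1}S(u_J)q^{-2\rho}$, the left-hand side is the sum in \eqref{eq:ptr}. The map $v\mapsto p(c\,\phi_v)$ commutes with $U$, so it is a scalar, which we compute on $v_\nu$.
\end{proof}

Let $\xi$ be a real linear form on $P$ with $\xi(\alpha_i)\ge0$ for all $i$ and $\xi(\delta)>0$. It grades the modules of $\cO$ with finite-dimensional components. A twist $\beta\Theta$ is \emph{$\xi$-triangular} if
\[
\Theta=1+\sum_{\eta,\eta'\ne0,\ \xi(\eta)=\xi(\eta')}\Theta_{\eta,\eta'},\qquad \Theta_{\e'}\in N^-_\eta\ot N^+_{\eta'} .
\]
We write $\Theta_{\alpha_i,\alpha_j}=M_{ij}f_i\ot e_j$. The series $\Psi=\Theta^{-1}\Xi$ has the same form, with matrix $-(1+M)$, and
\begin{equation}\label{eq:cJ}
c^{\beta\Theta}=\Psi\,\Pi\,\tau\,\Theta .
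\end{equation}
A \emph{first leg} of such a series is obtained by applying to its second factor a linear form on one component $N^+_{\eta'}$. \emph{Second legs} are defined symmetrically.

\begin{lemma}\label{lem:legs}
Let $J=\beta\Theta$ be $\xi$-triangular.
\begin{enumerate}
\item A subspace is stable if and only if it is preserved by all $a_\mu$, by the first legs of $\Theta$ and by the second legs of $\Psi$.
\item Suppose that $\Theta_{\eta,\eta'}=0$ whenever $\eta,\eta'$ have different heights, and that $1+M$ is invertible. Then every non-zero stable subspace of $V_\lambda$ contains $v_\lambda$. This applies to $\beta\Theta_\sC$ and to its mirror.
\end{enumerate}
\end{lemma}

\begin{proof}
The conditions in 1 are sufficient by \eqref{eq:cJ}. Conversely, let $W$ be stable, $v\in W$ and $v'\in V_\lambda$. Then
\[
(v_\lambda^*\ot1)c^J(v\ot v')=a_\lambda^{-1}(1\ot v_\lambda^*)\Theta(v\ot v')\in W .
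\]
The choice $v'=v_\lambda$ shows that $W$ is preserved by the diagonalizable operators $a_\lambda^{-1}$, and hence by all $a_\mu$. Arbitrary $v'$ then give all first legs of $\Theta$, by (F1). Thus $\Pi\tau\Theta(W\ot V')=V'\ot W$, and $\Psi$ must preserve this space.

In 2, the elements $\sum_j(1+M)_{ij}e_j$ are second legs of $\Psi$. So stable subspaces are $N^+$-invariant. The mirror of $\beta\Theta_\sC$ is triangular for the bicharacter $\beta_{21}$, and its matrix is conjugate to the transpose of $\sC(1-\sC)^{-1}$.
\end{proof}

\section{The main classification theorem and its consequences}

Let $Q=(\Gamma_1,\Gamma_2,\gamma,\omega)$ be a multiplicative BD quadruple. Let $\sC$ be the matrix with $\sC_{i,\gamma(i)}=1$ for $i\in\Gamma_1$ and all other entries zero. We put
\[
J_Q=\beta\,\Theta_\sC .
\]

\begin{theorem}[The main classification theorem]\label{thm:main}
For every regular twist $J$ of $U$ there are a multiplicative BD quadruple $Q$ and a regular gauge transformation $x$ such that $\Delta(x)J_Q=J(x\ot x)$. The quadruple is unique. The element $x$ is unique up to right multiplication by an $s\in T$ with $s(\alpha_i)=s(\alpha_{\gamma(i)})$ for $i\in\Gamma_1$.
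\end{theorem}

This contains Theorem \ref{thm:B}. It is proved in Section \ref{sec:proof}.

\subsection{Classification of twists for parabolic subalgebras}

\begin{proof}[Proof of Theorem \ref{thm:C}]
If $\Gamma_1\subseteq\Sigma$, then $J_Q$ belongs to $\mathcal P_\Sigma$. Conversely, let $J$ belong to $\mathcal P_\Sigma$ and take $Q,x$ as in Theorem \ref{thm:main}. The finite-dimensional spaces $W_\nu=U_\Sigma v_\nu$ are stable for $J$, so the spaces $x^{-1}W_\nu$ are stable for $J_Q$. They contain $v_\nu$ by Lemma \ref{lem:legs}.2. For $i\notin\Sigma$ the space $W_{\Lambda_i}$ is a line. Hence $\CC v_{\Lambda_i}$ is preserved by the first legs of $\Theta_\sC$, which gives $i\notin\Gamma_1$.

Since $J_Q$ preserves the line through $v_{-\lambda}\ot v_\nu$ and $xv_\nu\in W_\nu$, the element $x$ maps $v_{-\lambda}\ot v_\nu$ into $V_{-\lambda}\ot W_\nu$. By Lemma \ref{lem:Ur}.4 and (F2), $xv\in\mathcal P_\Sigma v$ for every $v$. In particular $xW_\nu=W_\nu$. The formula $\Delta(x^{-1})=J_Q(x^{-1}\ot x^{-1})J^{-1}$ now gives the same conclusion for $x^{-1}$.
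\end{proof}

\subsection{Continuous parameters and trigonometric $R$-matrices}\label{sec:trig}

Let $\gamma\colon\Gamma_1\to\Gamma_2$ be a nilpotent isometry. The vectors $\alpha_i-\alpha_{\gamma(i)}$ are linearly independent; let $L$ be the lattice they span. Because $\gamma$ is an isometry, the equations $\theta(\alpha_i-\alpha_{\gamma(i)},\cdot)=(\alpha_i+\alpha_{\gamma(i)},\cdot)$ have a skew-symmetric solution $\theta$. Then $\omega=q^\theta$ solves \eqref{eq:BD}, and all solutions form a torsor over $\Hom(\wedge^2(P/L),\CC^*)$. For $A_2^{(1)}$ and $\gamma\colon1\mapsto2$ we have $P/L\cong\ZZ^3\oplus\ZZ/3$. This torsor has $27$ components, and the exponentials $q^\theta$ fill only one of them.

The Cartan parameter $t_{\mathfrak h}$ of a quadruple in \cite{AM} gives the solution $\theta=2t_{\mathfrak h}$ on weights of level zero, with $\delta$ in its kernel. By the linear independence above, it extends to a solution on $P$. For such $\omega$ we may choose $\beta$ so that on level zero it factors through the quotient by $\ZZ\delta$. Then $J_Q$ acts on products of finite-dimensional modules of the quantum loop algebra. In the principal grading it is a polynomial in the quotient of the spectral parameters, so the twisted $R$-matrix is trigonometric. In this way every quadruple of \cite{AM} occurs in Theorem \ref{thm:main}.

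\section{Proof of the main classification theorem}\label{sec:proof}

We fix a regular twist $J$, with $J^{\pm1}$ both $r$-bounded.

\subsection{Automorphisms are locally finite}

The maps $\iota$ make $\bigoplus_nV_{n\rho}$ a graded coalgebra. The next lemma rests on the commutation relations of the quantum flag variety; compare \cite[Chapter 9]{Jo}.

\begin{lemma}\label{lem:coalg}
Let $Z=\bigoplus Z_n$ be a $U^{\ge0}$-invariant subcoalgebra with finite-dimensional components and $\dim Z_n=O(n^d)$. Then the vectors of $Z_n$ have depth at most $Dn+O(1)$, where $D$ is the largest height of $\rho-w\rho$ with $\ell(w)\le d$.
\end{lemma}

\begin{proof}
The graded dual $Z^*$ is an algebra generated by $Z_1^*$. Choose a weight basis of $Z_1$, and give each element of the dual basis the weight and depth of the corresponding vector. Let $\varphi,\psi$ be two such generators, of weights $\mu,\mu'$, with $\dep\varphi\le\dep\psi$. As $c$ acts on $\iota V_{2\rho}$ by $q^{-(\rho,\rho)}$, we have
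\[
q^{-(\rho,\rho)}\varphi\psi=q^{-(\mu,\mu')}\psi\varphi+\sum\psi'\varphi' .
\]
In each term of the sum, $\dep\varphi-\dep\varphi'=\dep\psi'-\dep\psi>0$. So these terms have a larger sum of squares of depths.

We filter $Z_n^*$ by this sum, which takes finitely many values on monomials of length $n$. Modulo the filtration, the generators commute up to non-zero scalars. Taking $\psi=\varphi$ and using (F3), we also see that $\varphi^2$ vanishes unless $\mu\in\sW\rho$. Hence $Z_n^*$ is spanned by ordered monomials in which each generator with weight outside $\sW\rho$ occurs at most once.

If a generator of weight $w\rho$ is not nilpotent, then $Z_n$ contains $V_{n\rho}[nw\rho]$ for all $n$. Then $\ell(w)\le d$ by (F4). So in a non-zero monomial of the above kind, all but a bounded number of factors have depth at most $D$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Let $g$ be a regular gauge transformation with $\Delta(g)J=J(g\ot g)$. In this proof the constants $C$ do not depend on $g$ or $n$, while the implied constants in $O(\cdot)$ may depend on $g$.

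Let $Z'$ be the subcoalgebra generated by the spaces $gD_n^r$. It is spanned by the middle legs of the twofold coproducts of their vectors. On a triple tensor product $g$ acts as $J_3\,g^{\ot3}J_3^{-1}$, so Lemma \ref{lem:Jn} gives $Z'_n\subseteq U^{[2r]}gD_n^{3r}$. The space $g\mathcal A_JD_n^{3r}$ is stable. By Lemma \ref{lem:stable}, the subcoalgebra $Z=U^{\ge0}Z'$ therefore satisfies
\[
Z_n\subseteq U^{[4r]}g\mathcal A_JD_n^{3r}\subseteq U^{[4r]}gD_n^{5r}.
\]
Since $g$ is regular, Lemma \ref{lem:Ur}.3 gives $\dim Z_n=O(n^{9rd_*})$. The exponent does not depend on $g$. By Lemma \ref{lem:coalg},
\begin{equation}\label{eq:depthg}
\text{the vectors of }gD_n^r\text{ have depth at most }Cn+O(1).
\end{equation}

Now fix $v\in V_\lambda$ and put $z_n=J_n(v^{\ot n})$. By Lemmas \ref{lem:Jn} and \ref{lem:Ur}.2, $\dep z_n\le Cn$. By (F2) and (F3), each weight component of $z_n$ is the image under a morphism of a vector $v_{-\pi}\ot v_{N\rho}$ with $N\le Cn$. We have
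\[
\Delta(g)(v_{-\pi}\ot v_{N\rho})=J(g\ot g)J^{-1}(v_{-\pi}\ot v_{N\rho})\in V_{-\pi}\ot U^{[r]}gD_N^r .
\]
The weight can only go up in the first factor. In the second factor, its height goes down by at most $Cn+O(1)$, by \eqref{eq:depthg}. So $\dep(gz_n)\le Cn+O(1)$. Since $(gv)^{\ot n}=J_n^{-1}gz_n$, Lemmas \ref{lem:Jn} and \ref{lem:Ur}.2 give
\[
n\dep(gv)\le Cn+O(1).
\]
Letting $n\to\infty$, we get $\dep(gv)\le C$ for all $g$.

This proves local finiteness on $V_\lambda$. The mirror twist gives it on $V_{-\lambda}$. It follows on $V_{-\lambda}\ot V_\nu$, and by (F2) on all integrable modules.
\end{proof}

\subsection{Construction of highest and lowest vectors}

Extend the $q$-adic valuation of $\mathbb Q(q)$ to a valuation $\val\colon\CC^*\to\mathbb R$, so that $\val(q)=1$. By \eqref{eq:kappa} and Theorem \ref{thm:A}, every integrable module is a direct sum $V=\bigoplus_{k}V^{k}$. Here $V^k$ is the sum of the generalized eigenspaces of $\kappa$ whose eigenvalues have valuation $k$. We call $k$ the \emph{slope}. Morphisms preserve slopes, and $J(V^k\ot V'^{\,k'})\subseteq(V\ot V')^{k+k'}$.

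\begin{lemma}\label{lem:slopes}
For every $k$, the projection of $V_\nu$ onto its part of slope at least $k$ kills all but finitely many weight spaces. So $V_\nu$ has a largest slope $\xi(\nu)$. For $a\ge0$,
\begin{equation}\label{eq:growth}
|\xi(\nu)-h(\nu)|\le C(1+|\nu|),\qquad \sum_{k\ge\xi(\nu)-a}\dim V_\nu^k\le e^{C\sqrt{1+a+|\nu|}} .
\end{equation}
\end{lemma}

\begin{proof}
Embed $V_{\pm\nu}$ into a product of $|\nu|$ modules $V_{\pm\Lambda_i}$ and a one-dimensional module. By Lemma \ref{lem:Jn}, the inverse of the iterated twist maps $U^{[r]}v_{\pm\nu}$ into the corresponding product of the fixed finite-dimensional spaces $U^{[3r]}v_{\pm\Lambda_i}$. So the slopes occurring in $U^{[r]}v_{\pm\nu}$ are within $C|\nu|$ of $\pm h(\nu)$. Hence those occurring in $v_{-\lambda}\ot v_{\nu}$ are within $C(|\lambda|+|\nu|)$ of $h(\nu-\lambda)$.

By (F2) and (F3), the slopes $k$ occurring in a vector of weight $\mu$ and depth $m$ in $V_\nu$ now satisfy
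\[
|k-h(\mu)|\le C\big(1+|\nu|+\sqrt{|\nu|m}\big).
\]
As $h(\mu)\le h(\nu)-2m$, this gives $k\le h(\nu)-m+C(1+|\nu|)$. All claims follow from these two inequalities and the dimension bound in (F3).
\end{proof}

\begin{lemma}\label{lem:linear}
The function $\xi$ extends to a linear form on $P$ with $\xi(\alpha_i)\ge0$ and $\xi(\delta)=h(\delta)>0$.
\end{lemma}

\begin{proof}
We have
\begin{equation}\label{eq:trop}
\xi(\lambda)+\xi(\mu)=\max\{\xi(\nu)\mid V_\nu\subseteq V_\lambda\ot V_\mu\}.
\end{equation}
We claim that $\xi(\mu)\le\xi(\lambda)$ for dominant $\mu\le\lambda$. At level zero $\xi=h$, so suppose that the level is positive. Then every weight of $V_\mu$ is a weight of $V_\lambda$ \cite[12.5]{Kac}. By \eqref{eq:trop}, for each $N$ some weight $\mu'$ of $V_\mu$ satisfies $\xi(N\rho+\mu')=\xi(N\rho)+\xi(\mu)$. The weight $N\rho+\mu'$ is dominant of level $O(N)$, so \eqref{eq:growth} gives $h(\mu')\ge-CN$. Thus $V_\lambda[\mu']$ has depth $O(N)$, and by (F3) it is killed by powers of the $E_i$ with exponent $O(\sqrt N)$. For large $N$, (F2) gives $V_{N\rho+\mu'}\subseteq V_{N\rho}\ot V_\lambda$. Now \eqref{eq:trop} proves the claim.

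It follows that the maximum in \eqref{eq:trop} equals $\xi(\lambda+\mu)$, and that $\xi(2\rho-\alpha_i)\le\xi(2\rho)$.
\end{proof}

\begin{proposition}\label{prop:lines}
There are a bicharacter $\beta$, an element $t\in T$ with $\val\circ\,t=\xi$, and vectors $\ell_{\pm\lambda}\in V_{\pm\lambda}$ with $\kappa\ell_{\pm\lambda}=t(\pm\lambda)\ell_{\pm\lambda}$, such that $\widetilde\Theta=\beta^{-1}J$ satisfies
\begin{equation}\label{eq:lines}
\widetilde\Theta(\ell_{\pm\lambda}\ot\ell_{\pm\mu})=\iota\,\ell_{\pm(\lambda+\mu)},\qquad \operatorname{ev}\widetilde\Theta(\ell_{-\lambda}\ot\ell_\lambda)=1 .
\end{equation}
Here $\iota$ and $\operatorname{ev}\colon V_{-\lambda}\ot V_\lambda\to\CC$ are the morphisms for $\Delta_\beta$, normalized on the vectors $v_{\pm\lambda}$.
\end{proposition}

\begin{proof}
Let $A_\lambda=V_\lambda^{\xi(\lambda)}$ and $\Sigma=\{i\mid\xi(\alpha_i)=0\}\ne I$. The modules $L_\lambda=U_\Sigma v_\lambda$, $\lambda\in P^+$, are simple and finite-dimensional over $U_\Sigma$. Their finite sums form a monoidal category $\mathcal L^+$. The space $\Hom_{U_\Sigma}(L_\nu,L_\lambda\ot L_\mu)$ equals $\Hom_U(V_\nu,V_\lambda\ot V_\mu)$ if $\xi(\nu)=\xi(\lambda+\mu)$, and is zero otherwise. So the restriction of $J$ to the largest slope makes $L_\lambda\mapsto A_\lambda$ a monoidal functor $\mathcal F$ from $\mathcal L^+$ to finite-dimensional vector spaces. By \eqref{eq:growth},
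\begin{equation}\label{eq:subexp}
\dim A_{n\lambda}\le e^{O(\sqrt n)} .
\end{equation}

Let $\chi=\sum_{i\notin\Sigma}\Lambda_i$. The module $L_\chi$ is one-dimensional, so $A_\chi^{\ot n}\cong A_{n\chi}$, and $A_\chi$ is a line by \eqref{eq:subexp}. Every finite-dimensional weight module $L$ over $U_\Sigma$ has $L\ot L_\chi^{\ot n}\in\mathcal L^+$ for large $n$. So we can extend $\mathcal F$ to all these modules by $\mathcal F(L)=\mathcal F(L\ot L_\chi^{\ot n})\ot A_\chi^{\ot(-n)}$. The extension is monoidal: the flip $L_\chi\ot L\to L\ot L_\chi$ is a morphism, and its image under $\mathcal F$ moves $A_\chi$ past $\mathcal F(L)$.

The larger category is rigid, with pivotal structure $q^{-2\rho}$. A monoidal functor preserves duals and quantum traces \cite[2.10, 4.7]{EGNO}. So the image of the pivotal structure is a monoidal automorphism $\kappa_1^{-1}$ of $\mathcal F$. It commutes with all monoidal automorphisms, in particular with $\kappa$, and
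\begin{equation}\label{eq:qdim}
\tr(\kappa_1^{-1}\mid A_\lambda)=\tr(q^{-2\rho}\mid L_\lambda).
\end{equation}

Let $\xi_1(\lambda)$ be the largest valuation of an eigenvalue of $\kappa_1$ on $A_\lambda$. The proof of Lemma \ref{lem:linear} shows that $\xi_1$ is linear and that $\xi_1(\alpha_i)\ge0$ for $i\in\Sigma$. No estimates are needed here, because the modules are finite-dimensional. The right-hand side of \eqref{eq:qdim} has valuation $-h(\lambda)$, so $\xi_1\ge h$ on $P^+$.

Put $\Sigma_1=\{i\in\Sigma\mid\xi_1(\alpha_i)=0\}$. If $\lambda\perp\Sigma_1$, then every summand $L_\nu\ne L_{n\lambda}$ of $L_\lambda^{\ot n}$ has $\xi_1(\nu)<n\xi_1(\lambda)$. So the $n$-th tensor power of the part of $A_\lambda$ of largest $\kappa_1$-valuation embeds into $A_{n\lambda}$. By \eqref{eq:subexp} this part is a line, and \eqref{eq:qdim} gives $\xi_1(\lambda)=h(\lambda)$. Lemma \ref{lem:rho} now forces $\Sigma_1=\varnothing$.

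Thus for every $\lambda$ we obtain a line $\CC\ell_\lambda\subseteq A_\lambda$. Let $\ell_\lambda^*$ be the linear form on $V_\lambda$ with $\ell^*_\lambda(\ell_\lambda)=1$ which kills the smaller slopes and the other generalized eigenspaces of $\kappa_1$. The twist $J$ identifies the product of the lines for $\lambda$ and $\mu$ with the line for $\lambda+\mu$, and does the same for the linear forms. So the lines form a twisted monoid algebra of $P^+\cong\mathbb N^{I}\times\ZZ$. Taking ordered monomials in its generators, we normalize the $\ell_\lambda$ so that its structure constants form a bicharacter $\beta$. This gives \eqref{eq:lines} with the plus sign. The element $\kappa$ acts on the lines by a character $t$.

The pairing $\operatorname{ev}\widetilde\Theta$ between $V_{-\lambda}$ and $V_\lambda$ is $\kappa$-invariant. Up to a scalar it is the usual pairing composed with $u_J$. As $u_J^{\pm1}$ are regular, it identifies $V_{-\lambda}$ with the restricted dual of $V_\lambda$. By Lemma \ref{lem:slopes}, $\ell^*_\lambda$ lies in the restricted dual. Let $\ell_{-\lambda}$ be the corresponding vector. The multiplicativity of the forms $\ell_\lambda^*$ gives \eqref{eq:lines} with the minus sign.
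\end{proof}

\subsection{Reduction to triangular form}

\begin{proposition}\label{prop:tri}
There is a natural automorphism $x$ of integrable modules with $xv_{\pm\lambda}=\ell_{\pm\lambda}$ and $\kappa x=xt$, such that $J'=\Delta(x)^{-1}J(x\ot x)$ is a $\xi$-triangular twist $\beta\Theta$.
\end{proposition}

\begin{proof}
All tensor products in this proof are formed with $\Delta_\beta$. For a morphism $f\colon V_{-\lambda}\ot V_\nu\to V$ put
\[
x\,f(v_{-\lambda}\ot v_\nu)=f\,\widetilde\Theta(\ell_{-\lambda}\ot\ell_\nu).
\]
The morphism $(1\ot\operatorname{ev}\ot1)(\iota\ot\iota)\colon V_{-\lambda-\pi}\ot V_{\pi+\nu}\to V_{-\lambda}\ot V_\nu$ respects the generating vectors. By \eqref{eq:lines} it also respects the vectors $\widetilde\Theta(\ell\ot\ell)$. By (F2), $x$ is therefore a well-defined natural endomorphism. It satisfies $xv_{\pm\lambda}=\ell_{\pm\lambda}$ and $\kappa x=xt$. From \eqref{eq:twist} and \eqref{eq:lines} we get
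\begin{equation}\label{eq:xmon}
x(v\ot v_\pi)=\widetilde\Theta(xv\ot\ell_\pi),\qquad x(v_{-\pi}\ot v)=\widetilde\Theta(\ell_{-\pi}\ot xv).
\end{equation}

\emph{Step 1: $x$ is injective on $V=V_{-\lambda}\ot V_\nu$.} Suppose that $xv=0$. By \eqref{eq:xmon}, $x$ kills $v_{-\pi}\ot v\ot v_{\pi'}$. As $x=1$ on the trivial module, every invariant linear form on $V_{-\pi}\ot V\ot V_{\pi'}$ vanishes on this vector. The same follows for $v\ot v_{\pi'}\ot v_{-\pi}$, since invariant forms can be rotated cyclically using $q^{-2\rho}$. By (F2), $v$ is then orthogonal to $V_{-\nu}\ot V_\lambda$ under the invariant pairing. So $v=0$.

\emph{Step 2: $x$ is bijective on $V_{\pm\lambda}$.} For $V\in\cO$ put
\[
d(V)=\sum_ke^{k}\dim V^k,\qquad d_0(V)=\sum_\mu e^{\xi(\mu)}\dim V[\mu].
\]
Both are additive and multiplicative. By \eqref{eq:growth},
\[
d(V_\nu)\le Ce^{C\sqrt{|\nu|}}e^{\xi(\nu)}\le Ce^{C\sqrt{|\nu|}}d_0(V_\nu).
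\]
The summands $V_\nu$ of $V_\lambda^{\ot n}$ have $|\nu|=O(n)$. So $d(V_\lambda)^n\le e^{O(\sqrt n)}d_0(V_\lambda)^n$, and hence $d(V_\lambda)\le d_0(V_\lambda)$. But $x$ is injective and maps $V_\lambda[\mu]$ to slope $\xi(\mu)$. So it is bijective on $V_\lambda$. The pairing $\operatorname{ev}\widetilde\Theta$ gives $\dim V_{-\lambda}^{-k}=\dim V_\lambda^k$, so $x$ is also bijective on $V_{-\lambda}$.

\emph{Step 3: $x$ is invertible.} Let $y\in V_{-\lambda}$ and $z=f\widetilde\Theta(\ell_{-\pi}\ot\ell_{\pi'})\in V_\nu$ for a morphism $f$. By Step 2 such vectors $z$ span $V_\nu$. Step 2 also gives $\widetilde\Theta(y\ot\ell_{-\pi})=xy'$ for some $y'\in V_{-\lambda}\ot V_{-\pi}$. By \eqref{eq:twist} and \eqref{eq:xmon},
\[
\widetilde\Theta(y\ot z)=(1\ot f)\widetilde\Theta(xy'\ot\ell_{\pi'})=x(1\ot f)(y'\ot v_{\pi'}).
\]
So $x$ is bijective on $V_{-\lambda}\ot V_\nu$. Every integrable module is the cokernel of a morphism between sums of such modules.

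\emph{Step 4: triangularity.} Let $\Theta=\Delta_\beta(x)^{-1}\widetilde\Theta(x\ot x)$. By \eqref{eq:xmon}, $\Theta$ fixes all vectors $v\ot v_\pi$ and $v_{-\pi}\ot v$. Let $v=f(v_{-\pi}\ot v_\nu)$ and $v'=f'(v_{-\lambda}\ot v_{\pi'})$. Computing the fourfold iterate of $\Theta$ in two ways gives
\begin{equation}\label{eq:four}
\Theta(v\ot v')=(f\ot f')\big(v_{-\pi}\ot\Theta(v_\nu\ot v_{-\lambda})\ot v_{\pi'}\big).
\end{equation}
Fix $\eta,\eta'$. For large $\nu_i,\lambda_i$, the component of $\Theta(v_\nu\ot v_{-\lambda})$ of weight $(\nu-\eta,\eta'-\lambda)$ is $\Theta_{\eta,\eta'}(v_\nu\ot v_{-\lambda})$ for a unique $\Theta_{\eta,\eta'}\in N^-_\eta\ot N^+_{\eta'}$. By \eqref{eq:multi}, $N^-$ acts only on the second factor of $v_{-\pi}\ot v_\nu$, and $N^+$ only on the first factor of $v_{-\lambda}\ot v_{\pi'}$. So by \eqref{eq:four}, $\Theta_{\eta,\eta'}$ also gives the corresponding component of $\Theta(v\ot v')$. Taking $v\ot v'=v_{\nu'}\ot v_{-\lambda'}$ shows that it does not depend on $\nu$ and $\lambda$. Hence $\Theta=\sum\Theta_{\eta,\eta'}$ on all integrable modules.

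The vectors fixed by $\Theta$ show that the only term with $\eta=0$ or $\eta'=0$ is $1$. By \eqref{eq:kappa}, $\Theta$ commutes with $t\ot t$. So $\xi(\eta)=\xi(\eta')$ in every non-zero term.
\end{proof}

\subsection{Identification of the principal grading}

We do not yet know that $x$ or $J'$ is regular. However, $x$ transports two properties of $J$ to $J'$. Every vector lies in a finite-dimensional stable subspace, and \eqref{eq:ptr} holds with $t$ in place of $\kappa$. We combine them with the following lemma, whose proof follows the method of Heckenberger and Kolb \cite{HK}.

\begin{lemma}\label{lem:coideal}
Let $W\ne0$ be a finite-dimensional $T$-invariant subspace of $V_\rho$. Put
\[
\cK(W)=\{y\in U\mid \Delta(y)(W\ot V')\subseteq W\ot V'\ \text{ for all }V'\in\cO\}.
\]
There are $w\in\sW$ and $\Sigma\subsetneq I$ with the following properties.
\begin{enumerate}
\item For each $\nu\in P^+$, $\cK(W)$ preserves the sum $B_\nu$ of the spaces $V_\nu[\mu]$ with $w\mu\in\nu+\ZZ\Sigma$.
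\item If $w$ lies in the parabolic subgroup $\sW_\Sigma$, then $F_iW\subseteq W$ implies $E_iW\subseteq W$, for every $i$.
\end{enumerate}
\end{lemma}

\begin{proof}
By (F1), $\cK(W)$ is a right coideal subalgebra containing $T$. It contains $E_i$ (or $F_i$) exactly when this element preserves $W$. Let $\sigma(W)$ be the sum of the weights of $W$, with multiplicities.

Suppose that $F_i$ preserves $W$ and $E_i$ does not. For $n\ge0$, $F_i^n$ embeds the part of $W$ with $\mu_i=n$ into the part with $\mu_i=-n$. If all these maps were bijective, $W$ would be a sum of full $F_i$-strings, and so would be $E_i$-invariant. Hence $\sigma(W)_i<0$. Lusztig's operator $\mathsf T_i=T''_{i,1}$ acts on a tensor product as $\mathsf T_i\ot\mathsf T_i$ composed on the right with a series in $F_i\ot E_i$ with constant term $1$ \cite[5.3.4]{Lu}. So $\mathsf T_i(W\ot V')=\mathsf T_iW\ot V'$, and
\[
\mathsf T_i\cK(W)\mathsf T_i^{-1}\subseteq\cK(\mathsf T_iW),\qquad h(\sigma(\mathsf T_iW))>h(\sigma(W)).
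\]
We repeat this step as long as possible. The process stops, because $h(\sigma)$ grows by integers and is at most $h(\rho)\dim W$. Let $W'$ be the final subspace, $w$ the product of the reflections used, and $\cK=\cK(W')$. Let $\Sigma=\{i\mid F_i\in\cK\}$. Then $E_i\in\cK$ for $i\in\Sigma$, and $\Sigma\ne I$ because $V_\rho$ is simple and infinite-dimensional. The weight $\sigma(W')=w\sigma(W)$ is fixed by $\sW_\Sigma$. So if $w\in\sW_\Sigma$, no step was made. This proves 2.

For 1 it suffices to show that $\cK\subseteq\mathcal P_\Sigma$. First,
\[
\cK=(\cK\cap U^-)\,\CC T\,(\cK\cap U^+).
\]
Indeed, write a homogeneous element of $\cK$ in the triangular decomposition. The two extreme components of its coproduct show that the $U^\pm$-factors of its part of largest height lie in $\cK$. Subtract this part and use induction, as in \cite[Proposition 2.1]{HK}.

Let $r_i,r_i'$ be the skew derivations of $U^-$ given by the components of the coproduct with $F_i$ in the second and in the first factor. The coideal property shows that every $r_i$ preserves $\cK\cap U^-$. The commutator $[E_j,y]$ is a combination of $r_j(y)K_j$ and $r'_j(y)K_j^{-1}$ with non-zero coefficients. So $r'_j$ also preserves $\cK\cap U^-$ for $j\in\Sigma$.

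Suppose that $0\ne y\in\cK\cap U^-_{-\eta}$ with $\eta\notin\ZZ\Sigma$ of minimal height. Then $\eta$ is not simple, by the definition of $\Sigma$. By minimality $r_jy=r_j'y=0$ for $j\in\Sigma$. A non-zero element of positive height is not killed by all $r_i$, nor by all $r_i'$ \cite[1.2.15]{Lu}. So $r_iy\ne0$ for some $i\notin\Sigma$, and $\eta-\alpha_i\in\ZZ\Sigma$ by minimality. Then $r'_jr_iy\neq0$ for some $j\in\Sigma$. This is impossible, since $r_i$ and $r'_j$ commute up to a scalar.
\end{proof}

\begin{proposition}\label{prop:principal}
We have $\xi=h$. Moreover, there is no $i$ with $\sum_\eta\Theta_{\eta,\alpha_i}=-f_i\ot e_i$.
\end{proposition}

\begin{proof}
Call a subspace \emph{good} if it is stable for $J'$ and $t$-invariant. Since $t$ normalizes $\mathcal A_{J'}$, every vector lies in a finite-dimensional good subspace.

If $\eta\in\ZZ I$ and $a_\mu(\eta)=1$ for all $\mu$, then $(\eta,\eta)=0$, so $\eta\in\ZZ\delta$. If also $t(\eta)=1$, then $\eta=0$. By Lemma \ref{lem:legs}.1, good subspaces are therefore $T$-invariant. If $W$ is good, then so is $J'(W\ot V')$, and by the same lemma this space equals $W\ot V'$. So the weight components of the first legs of $\Theta$ and of the second legs of $\Psi$ lie in $\cK(W)$.

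Fix a finite-dimensional good subspace $0\ne W\subset V_\rho$, and take $w,\Sigma,B_\nu$ from Lemma \ref{lem:coideal}. By the previous paragraph and Lemma \ref{lem:legs}.1, each $B_\nu$ is good. Multiplying $w$ on the left by an element of $\sW_\Sigma$, we may assume that $\xi'=\xi\circ w^{-1}$ is non-negative on the $\alpha_i$ with $i\in\Sigma$. Put $\chi_\nu=\tr(t^{-1}\mid B_\nu)$. It is the value at $wt^{-1}$ of the character of $U_\Sigma v_\nu$, so $\val\chi_\nu\ge-\xi'(\nu)$. Call $\nu$ \emph{sharp} if equality holds.

The subspace $J'(B_\nu\ot B_\nu)$ is good, hence $T$-invariant. Filtering by the depth of the first factor shows that it has the same weights as $B_\nu\ot B_\nu$. The latter is a sum of full weight spaces of $V_\nu\ot V_\nu$. So $J'$ preserves $B_\nu\ot B_\nu$. It also commutes with $t\ot t$. Use \eqref{eq:ptr} with a weight basis and $v\in B_\nu$. As $B_\nu$ is stable, only the basis vectors in $B_\nu$ contribute. Taking the trace against $t^{-1}$, we obtain
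\[
\tr\big(c\,(t^{-1}\ot t^{-1})\mid B_\nu\ot B_\nu\big)=q^{-(\nu,\nu)-h(\nu)}\chi_\nu .
\]
The summand $V_{2\nu}$ contributes $q^{-(\nu,\nu)}\chi_{2\nu}$ to the left-hand side. The other summands $V_\pi$ that contribute have $\pi<2\nu$ and $\pi\in2\nu+\ZZ\Sigma$. For them $\xi'(\pi)\le2\xi'(\nu)$, and by (F5) the eigenvalues of $c$ have valuation greater than $-(\nu,\nu)$. Hence
\begin{equation}\label{eq:sharp}
\val\big(\chi_{2\nu}-q^{-h(\nu)}\chi_\nu\big)>-2\xi'(\nu).
\end{equation}

By \eqref{eq:sharp}, $\xi'(\nu)\ge h(\nu)$ if $\nu$ is sharp, with equality if $2\nu$ is sharp too. Let $\Sigma_1=\{i\in\Sigma\mid\xi'(\alpha_i)=0\}$. Every $\nu\perp\Sigma_1$ is sharp, since $\xi'$ then attains its maximum on $U_\Sigma v_\nu$ only at $v_\nu$. So $\xi'(\nu)=h(\nu)$ for these $\nu$, and by Lemma \ref{lem:rho} no other weight is sharp.

Now write $\chi_\rho^2=\sum m_\pi\chi_\pi$ using the decomposition over $U_\Sigma$. Among the terms with $\xi'(\pi)=2\xi'(\rho)$, exactly one has $\pi\perp\Sigma_1$, and it has $m_\pi=1$. This is because $U_{\Sigma_1}v_\rho$ is self-dual up to a character. Hence $\rho$ is sharp, so $\Sigma_1=\varnothing$ and $\xi'=h$. As $\xi=h\circ w$ is dominant, we get $w=1$ and $\xi=h$. By Lemma \ref{lem:coideal}.2 we have also shown:
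\begin{equation}\label{eq:FE}
\text{a finite-dimensional good subspace of $V_\rho$ preserved by $F_i$ is preserved by $E_i$.}
\end{equation}

Suppose now that $\sum_\eta\Theta_{\eta,\alpha_i}=-f_i\ot e_i$. Then $f_i$ is a first leg of $\Theta$, so $F_i$ preserves all good subspaces. Also $\Psi^{-1}=\cR\Theta$ has no term whose second factor has weight $\alpha_i$. The operators $(1\ot\varphi)(c^{J'})^{-1}(v'\ot\cdot\,)$ span a unital algebra $\mathcal A'$, which is normalized by $t$. Put
\[
W=\{v\in V_\rho\mid v_\rho^*(\mathcal A'v)=0\}.
\]
This space is $t$-invariant and $(c^{J'})^{-1}(V'\ot W)\subseteq W\ot V'$. The inclusion is an equality, as the components of the $h$-grading are finite-dimensional. So $W$ is good. It does not contain $v_\rho$. It contains $f_iv_\rho$, because by \eqref{eq:cJ}
\[
(v_\rho^*\ot1)(c^{J'})^{-1}(v'\ot f_iv_\rho)=(1\ot v_\rho^*)\Pi^{-1}\Psi^{-1}(v'\ot f_iv_\rho)=0 .
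\]
The intersection of $W$ with a finite-dimensional good subspace containing $f_iv_\rho$ contradicts \eqref{eq:FE}.
\end{proof}

\subsection{End of the proof}

\begin{proposition}\label{prop:rigid}
We have $\Theta=\Theta_\sC$ for an admissible matrix $\sC$.
\end{proposition}

\begin{proof}
Call $h(\eta)=h(\eta')$ the degree of $\Theta_{\eta,\eta'}$. Suppose that $\Theta$ and $\Theta_\sC$ agree in degrees below $k$, where $\sC$ is admissible and supported on the indices with $h(\alpha_i)<k$. Let $D$ be the part of degree $k$ of $\Theta-\Theta_\sC$.

Fix $i$ with $h(\alpha_i)<k$. Take the component of \eqref{eq:twist} whose first factor has weight $-\alpha_i$ and whose third factor has degree $k$. Subtracting the equations for $\Theta$ and $\Theta_\sC$, we find that every first leg $y=\sum y_\eta$ of $D$, $y_\eta\in N^-_\eta$, satisfies
\[
\partial_i(y)\,b_i=\sum_jM_{ij}[e_j,y].
\]
Here $\partial_i$ is defined by $\Delta_\beta y=1\ot y+\sum f_i\ot\partial_i(y)b_i+\cdots$. Comparing weights gives
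\[
\partial_i(y_\eta)\,b_i=\sum_jM_{ij}[e_j,y_{\eta-\alpha_i+\alpha_j}].
\]
By \eqref{eq:lin}, $M_{ij}\ne0$ implies $\zeta(\alpha_j)>\zeta(\alpha_i)$, with $\zeta$ as in Section \ref{sec:BDtwists}. Suppose that $y_\eta\ne0$ for a non-simple $\eta$, and choose such an $\eta$ with $\zeta(\eta)$ maximal. Every $i$ in its support has $h(\alpha_i)<k$, and the right-hand side vanishes. So all $\partial_i$ kill $y_\eta$, which is a contradiction.

Thus the first legs of $D$ are combinations of the $f_i$. The same argument, with the outer factors exchanged and $\zeta$ minimal, shows that its second legs are combinations of the $e_j$. In particular, all terms of $\Theta$ of degree at most $k$ have legs of equal height.

From now on let $M$ be the block on the indices with $h(\alpha_i)=k$. By \eqref{eq:multi}, the coefficient of $f_i\ot\,\cdot\,\ot e_j$ in \eqref{eq:twist} is the equation
\[
M_{ij}(b_i-a_j)=\sum_mM_{im}M_{mj}(a_m-b_m).
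\]
With the diagonal matrices $\mathsf A=(a_i)$ and $\mathsf B=(b_i)$ this reads
\begin{equation}\label{eq:quad}
(1+M)\,\mathsf B\,M=M\,\mathsf A\,(1+M).
\end{equation}
So $\ker(1+M)$ is invariant under $\mathsf B(\mu)$ for all $\mu\in P$. As the $b_i$ are distinct, it is spanned by coordinate vectors. If it contained the $i$-th one, we would have $\sum_\eta\Theta_{\eta,\alpha_i}=-f_i\ot e_i$. Proposition \ref{prop:principal} excludes this, so $1+M$ is invertible.

Put $\sC'=M(1+M)^{-1}$. Then \eqref{eq:quad} says that $\mathsf B\sC'=\sC'\mathsf A$, which means that $\sC'$ is admissible. By \eqref{eq:lin}, $\Theta$ and $\Theta_{\sC+\sC'}$ agree in degrees at most $k$. The proposition follows by induction on $k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Propositions \ref{prop:tri} and \ref{prop:rigid}, $\Delta(x)J'=J(x\ot x)$ with $J'=\beta\Theta_\sC$. We show that $x$ is regular. The space $x^{-1}\mathcal A_Jv_\nu$ is stable for $J'$, so it contains $v_\nu$ by Lemma \ref{lem:legs}.2. Thus $\ell_\nu\in U^{[2r]}v_\nu$ by Lemma \ref{lem:stable}.1. The mirror twists give $\ell_{-\lambda}\in U^{[2r]}v_{-\lambda}$. Hence
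\[
\Delta(x)(v_{-\lambda}\ot v_\nu)\in\CC\,J(\ell_{-\lambda}\ot\ell_\nu)\subseteq U^{[6r]}(v_{-\lambda}\ot v_\nu)
\]
by Lemma \ref{lem:Ur}.4. By (F2), $x$ is $6r$-bounded. Its inverse $u_{J'}^{-1}S(x)u_J$ is regular by \eqref{eq:ugauge}.

The positions of the non-zero entries of $\sC$, together with $\omega$, define a quadruple $Q$. Conjugation by $s\in T$ multiplies $\sC_{i,\gamma(i)}$ by $s(\alpha_{\gamma(i)}-\alpha_i)$. These differences are linearly independent, so we can make all non-zero entries equal to $1$. This proves existence.

For uniqueness, let $\Delta(y)J_{Q'}=J_Q(y\ot y)$ for a regular gauge transformation $y$. All terms of $J_Q-\beta$ have total $h$-degree zero and positive total $\zeta$-degree. Also $\kappa_\beta=q^{2\rho}$. So $\kappa_{J_Q}-q^{2\rho}$ preserves the $h$-grading and raises $\zeta$, and the slope decomposition for $J_Q$ is the $h$-grading. The same holds for $J_{Q'}$. By \eqref{eq:ugauge}, $y$ preserves this grading on $V_{\pm\lambda}$. So $yv_{\pm\lambda}=s(\pm\lambda)v_{\pm\lambda}$ for some scalars $s(\pm\lambda)$.

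Evaluating the gauge equation on $v_\lambda\ot v_\mu$ shows that $\beta/\beta'$ is symmetric on $P^+$. So $\omega=\omega'$ and $\beta=\beta'$, and $s$ is multiplicative on $P^+$. Evaluating it on $v_{-\lambda}\ot v_\nu$ shows that $y$ multiplies this vector by $s(-\lambda)s(\nu)$. For $\nu=\lambda$ the invariant pairing gives $s(-\lambda)s(\lambda)=1$. Thus $s$ defines an element of $T$, and $y=s$ by (F2). Conjugation by $s$ does not change the positions of the non-zero entries of $\sC$, so $Q=Q'$ by \eqref{eq:lin}. It fixes $J_Q$ exactly when $s(\alpha_i)=s(\alpha_{\gamma(i)})$ for all $i\in\Gamma_1$.
\end{proof}

\end{document}
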